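\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vc}{\circledast}
\newcommand{\cc}{\boxtimes}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\xbp}{x^{\mathrm{BP}}}
\newcommand{\fB}{f_{\mathrm{Bethe}}}
\allowdisplaybreaks

\begin{document}

\title{The Bethe Free Energy of LDPC Codes\\ at All Noise Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Bethe formula gives the free energy and the conditional entropy of a random regular LDPC$(l,r)$ code, for all degrees $2\le l<r$, all binary memoryless symmetric channels and all noise levels. When $r\le 2l$, $r\le e^{l/\ln l-1}$ or $l=2$, we show that the messages computed by belief propagation give the exact value everywhere above the MAP threshold. Some restriction is necessary: for every $l\ge3$ and all large $r$, this last statement is false on a channel that mixes erasures and bit flips.
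\end{abstract}

\section{Introduction}

The Bethe approximation expresses the free energy of a graphical model through the messages of Belief Propagation (BP). For low-density parity-check (LDPC) codes this raises two questions. Is the approximation asymptotically exact for a suitable choice of messages? If so, are these the messages that the BP algorithm finds?

Macris and Vuffray \cite{MV12,MV16} answered both questions positively for regular codes with odd variable degree $l$, on a binary symmetric channel (BSC) with flip probability close to $1/2$. Their tool is a polymer expansion of the loop series. In \cite{MV16} they suggest that the result should hold at every noise level above the MAP threshold.

The averaged form of the first question is Montanari's conjecture \cite{Mon05} that the replica-symmetric formula gives the conditional entropy on any binary memoryless symmetric (BMS) channel. Lower bounds were proved in \cite{Mon05,KM09} under conditions on the check degrees or on the channel, and equality is known on the erasure channel (BEC) \cite{MMU}. The corresponding conjecture for generator-matrix codes is settled in \cite{CKPZ,CHLMPP}, whose hypotheses exclude hard constraints. The second question is closely tied to the Maxwell construction \cite{MMRU}. The strongest result on general channels that we know is due to Giurgiu, Macris and Urbanke \cite{GMU}. They answer both questions in averaged form when the check degree $r$ is even and the degrees are large enough for the threshold saturation theorem of \cite{KRU} to apply.

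Here we answer the first question for all regular ensembles and all BMS channels (Theorem \ref{t1}). We answer the second positively, again on all BMS channels, for a range of degrees that contains every regular ensemble of rate at most $1/2$, and in particular $(3,6)$ (Theorem \ref{t2}). Finally we show that for general degrees and channels the answer to the second question is negative (Theorem \ref{t3}). For the BSC itself, the second question remains open in a window of noise levels when $r$ is outside our range.

The proof of Theorem \ref{t1} adapts to parity checks the strategy of \cite{CKPZ,CHLMPP}, which combines interpolation \cite{Mon05}, pinning \cite{Mon08} and the Aizenman--Sims--Starr scheme \cite{ASS}. Theorem \ref{t2} rests on the moment expansion of the Bethe entropy at a fixed point of density evolution. The sign of this quantity was studied in \cite{KRU,Boc}, and recently for MacKay--Neal codes in \cite{Kas}. We use its monotonicity to compare two fixed points. The ensembles $(3,5)$ and $(3,6)$ need a further stability argument.

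\section{Preliminaries}

Fix integers $2\le l<r$. The Tanner graph $\Gamma$ is uniform in the set $\mathcal B(l,r,n)$ of simple bipartite graphs with $n$ variable nodes $i$ of degree $l$ and $nl/r$ check nodes $a$ of degree $r$. By symmetry we may assume that the all-zero word is sent. The half-log-likelihood ratios $h_i\in(-\infty,+\infty]$ are then i.i.d. with a symmetric density $c$. We set
\begin{equation}
Z=\sum_{\underline s\in\{0,1\}^n}\prod_a\mathbb I\Bigl(\bigoplus_{i\in\partial a}s_i=0\Bigr)\prod_{i:\,s_i=1}e^{-2h_i}.
\end{equation}
This is the partition function of \cite{MV12} multiplied by $e^{-\sum_i h_i}$, so that $\E_{\underline h}\ln Z=H(\underline X|\underline Y)$. Entropies are in nats, $h_2$ is the binary entropy function, and $\E$ averages over all randomness.

We use the following standard facts about symmetric densities \cite[Ch.~4]{RU}, \cite[Sec.~II]{KYMP}. Write $\vc$ and $\cc$ for the variable and check convolutions, and $\Delta_0$ and $\Delta_\infty$ for the useless and perfect channels. For $h$ with density $x$ let
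\[
m_k(x)=\E\tanh^{2k}h,\qquad \gamma_k=\frac1{2k(2k-1)}\qquad(k\ge1).
\]
Then $\sum_k\gamma_k=\ln2$, and the entropy $H(x)=\E\ln(1+e^{-2h})$ satisfies
\begin{align}
H(x)&=\sum_k\gamma_k(1-m_k(x)),\nonumber\\
m_k(x\cc x')&=m_k(x)\,m_k(x'),\nonumber\\
H(x\vc x')&=\sum_k\gamma_k(1-m_k(x))(1-m_k(x')).\label{dual}
\end{align}
The last line is the duality rule $H(x\vc x')+H(x\cc x')=H(x)+H(x')$. The densities form a compact space for the metric $\sum_k\gamma_k|m_k(x)-m_k(x')|$, and both convolutions are bilinear and continuous. We write $x\preceq x'$ if $x'$ is degraded with respect to $x$. This order is closed, is preserved by both convolutions, and implies $m_k(x)\ge m_k(x')$. Monotone sequences converge.

Throughout, $y=x^{\cc(r-1)}$, and likewise for $y'$ and $\tilde y$. Density evolution is the monotone map
\[
T_cx=c\vc y^{\vc(l-1)} .
\]
Its limit $\xbp=\lim_tT_c^t\Delta_0$ is a fixed point, and every fixed point $x$ satisfies $x\preceq\xbp$.

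\section{The Bethe Approximation}

Given messages $\underline\eta=(\eta_{i\to a})$, put $\tanh\hat\eta_{a\to i}=\prod_{j\in\partial a\setminus i}\tanh\eta_{j\to a}$. One BP iteration replaces $\eta_{i\to a}$ by
\[
\eta'_{i\to a}=h_i+\sum_{b\in\partial i\setminus a}\hat\eta_{b\to i}.
\]
We measure the error in the BP equations by
\[
\mathrm{err}(\underline\eta)=\frac1{nl}\sum_{(i,a)}|\tanh\eta'_{i\to a}-\tanh\eta_{i\to a}| .
\]
In our normalization the Bethe free energy is $\fB(\underline\eta)=\frac1n(\sum_aF_a+\sum_iF_i-\sum_{(i,a)}F_{ia})$, where
\begin{align*}
F_a&=\ln\tfrac12\Bigl(1+\prod_{i\in\partial a}\tanh\eta_{i\to a}\Bigr),\qquad F_{ia}=F_a,\\
F_i&=\ln\bigl(1+e^{-2h_i-2\sum_{a\in\partial i}\hat\eta_{a\to i}}\bigr)-\sum_{a\in\partial i}\ln\bigl(1+e^{-2\hat\eta_{a\to i}}\bigr).
\end{align*}
The trivial solution $\eta\equiv+\infty$ has $\fB=0$. Averaging over independent messages of density $x$ gives the \emph{Bethe entropy}
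\begin{equation}\label{S}
S_c(x)=H(c\vc y^{\vc l})-lH(y)+\Bigl(l-\frac lr\Bigr)H(x^{\cc r}).
\end{equation}
Let $\hh(c)=\max_xS_c(x)$. Note that $\hh(c)\ge S_c(\Delta_\infty)=0$.

\begin{theorem}\label{t1}
For all $2\le l<r$ and every BMS channel $c$,
\begin{equation}\label{rs}
\lim_{n\to\infty}\E\Bigl|\frac1n\ln Z-\hh(c)\Bigr|=0 .
\end{equation}
Moreover, for each $\delta>0$ there are $\epsilon\le\delta$, a density $x$ and an integer $t$ with the following property. Run $t$ BP iterations from i.i.d. messages of density $x$, each $h_i$ being replaced by $+\infty$ with probability $\epsilon$. Then the resulting messages satisfy, for the original fields $\underline h$,
\begin{equation}\label{approx}
\limsup_{n\to\infty}\E\Bigl[\Bigl|\frac1n\ln Z-\fB(\underline\eta)\Bigr|+\mathrm{err}(\underline\eta)\Bigr]\le\delta .
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{rs}, $\frac1nH(\underline X|\underline Y)\to\hh(c)$ in $L^1$ over the ensemble. This is Montanari's conjecture for regular LDPC codes. For a degraded family of channels, being above the MAP threshold means $\hh(c)>0$.
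\end{remark}

The messages in \eqref{approx} use side information about the codeword. Let $\underline\eta^{(t)}$ denote instead the messages of the ordinary BP decoder after $t$ iterations started from $0$.

\begin{theorem}\label{t2}
Suppose that $l=2$ or $r\le\max\{2l,\,e^{l/\ln l-1}\}$. For every BMS channel $c$ we have $\hh(c)=\max\{0,S_c(\xbp)\}$, and
\begin{equation}\label{bp}
\lim_{t\to\infty}\limsup_{n\to\infty}\E\Bigl|\frac1n\ln Z-\max\{0,\fB(\underline\eta^{(t)})\}\Bigr|=0 .
\end{equation}
For arbitrary $(l,r)$ the same conclusions hold whenever $\hh(c)>\Phi^*$, and in particular whenever $H(c)>\frac lr\ln2+\Phi^*$. Here $\Phi^*<(1-\frac lr)\ln2$ is the explicit constant in \eqref{Phi}.
\end{theorem}

\begin{remark}
For the degrees of Theorem \ref{t2}, BP thus computes the free energy of the instance everywhere above the MAP threshold. This threshold equals the area threshold of \cite{KRU}, at which $S_c(\xbp)$ becomes positive.
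\end{remark}

\begin{remark}
On a BSC with $|h_i|=h$ small, BP is a contraction of the ball $\|\underline\eta\|_\infty\le2h$. So $\underline\eta^{(t)}$ converges uniformly to the high-noise solution of \cite{MV12}, and the last part of Theorem \ref{t2} shows that this solution is exact for even $l$ too. The result of \cite{MV12} has a rate in $n$ and is uniform in $\underline h$. We claim neither property.
\end{remark}

\begin{theorem}\label{t3}
For every $l\ge3$ there is $r_0(l)$ such that, for all $r\ge r_0(l)$, some channel $c=\epsilon\Delta_0+(1-\epsilon)\mathrm{BSC}(p)$ satisfies
\[
S_c(\xbp)<0<\hh(c).
\]
In particular \eqref{bp} fails. For large $l$ one can take $r_0(l)=e^{5l}$.
\end{theorem}

\begin{remark}
For large $l$, Theorems \ref{t2} and \ref{t3} show that \eqref{bp} holds on all channels up to $\ln r=l/\ln l-1$, and no longer does so from $\ln r=5l$ on. The counterexample is not a BSC. For the BSC with $r$ outside the range of Theorem \ref{t2}, we do not decide \eqref{bp} in the window $0<\hh(c)\le\Phi^*$.
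\end{remark}

\section{The Bethe Entropy at Fixed Points}

We drop the index $c$ when no confusion is possible, and write $m_k=m_k(x)$. By \eqref{S}, $S_c(x)$ increases when $c$ is degraded. The first lemma is a standard property of the potential (cf.\ \cite{KYMP}).

\begin{lemma}\label{ascent}
If $x$ and $Tx$ are comparable for $\preceq$, then $T^tx$ converges to a fixed point $x'$ with $S(x')\ge S(x)$. The maximum of $S$ is attained at a fixed point.
\end{lemma}

\begin{proof}
We have $S(x)=H(c\vc y^{\vc l})-l\sum_k\gamma_kg(m_k)$, where $g'(z)=-(r-1)(1-z)z^{r-2}$. Let $m_k'=m_k(Tx)$. Replace the $l$ copies of $y$ by $(Tx)^{\cc(r-1)}$ one at a time. By \eqref{dual} and comparability, each replacement increases the first term by at least $-\sum_k\gamma_k(1-m_k')(m_k'^{\,r-1}-m_k^{r-1})$. Hence
\[
S(Tx)-S(x)\ge l\sum_k\gamma_k\int_{m_k}^{m_k'}(m_k'-z)\,d(z^{r-1})\ge0 .
\]
Iterating gives the first claim.

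For any $x$, the derivative of $S(x+s(Tx-x))$ at $s=0$ is $l(r-1)\sum_k\gamma_km_k^{r-2}(m_k'-m_k)^2$. So a maximizer is a fixed point or equals $\Delta_0$. In the latter case $\xbp$ is also a maximizer, by the first claim.
\end{proof}

At a fixed point, $c\vc y^{\vc l}=x\vc y$. Then \eqref{dual} gives an expression that no longer involves the channel:
\begin{align}
S(x)&=\sum_k\gamma_kP(m_k),\label{SP}\\
P(z)&=(1-z)\bigl(1+(l-1)z^{r-1}\bigr)-\frac lr(1-z^r).\nonumber
\end{align}
Put $M=(l-1)(r-1)$. We have $P(1)=0$ and
\begin{align}
P'(z)&=Mz^{r-2}(1-z)-(1-z^{r-1})\nonumber\\
&=(1-z)z^{r-2}\Bigl(M-\sum_{j=0}^{r-2}z^{-j}\Bigr).\label{Pprime}
\end{align}
Let $m_*\in(0,1]$ solve $\sum_{j=0}^{r-2}m_*^{-j}=M$. Then $P$ decreases on $[0,m_*]$, and is increasing and nonpositive on $[m_*,1]$. Define
\begin{equation}\label{Phi}
\Phi(\rho)=\sum_k\gamma_kP(\rho^k),\qquad\Phi^*=\max_{m_*\le\rho\le1}\Phi(\rho).
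\end{equation}
Since $P(z)<P(0)=1-l/r$ for $z>0$, we have $0\le\Phi^*<(1-l/r)\ln2$. For $l=2$ we have $m_*=1$ and $\Phi^*=0$.

The next lemma compares a fixed point with a BSC, whose moments are $\rho^k$. Related extremal problems are treated in \cite{Boc}.

\begin{lemma}\label{cross}
Let $x$ be a fixed point with $S(x)>0$ and $m_1\ge m_*$. There is $\rho\in[m_1,1)$ such that $S(x)\le\Phi(\rho)$, and such that $m_k\le m_*$ whenever $\rho^k\le m_*$.
\end{lemma}

\begin{proof}
Since $S(x)>0$, some $m_k$ is less than $m_*$. The function $\mu(s)=\E|\tanh h|^{2s}$ is continuous and nonincreasing, so $\mu(s)=m_*$ for some real $s\ge1$. Put $\rho=m_*^{1/s}$. Because $\mu(k)^{1/k}$ is nondecreasing, $m_*\le m_k\le\rho^k$ for $k\le s$, and $\rho^k\le m_k\le m_*$ for $k\ge s$. In both cases $P(m_k)\le P(\rho^k)$.
\end{proof}

\begin{corollary}\label{cor}
If $\hh(c)>\Phi^*$, then $\hh(c)=S_c(\xbp)$.
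\end{corollary}

\begin{proof}
Let $x$ be a maximizing fixed point. Lemma \ref{cross} forces $m_1<m_*$. Since $x\preceq\xbp$, we get $m_k(\xbp)\le m_k<m_*$ for all $k$. As $P$ decreases on this range, \eqref{SP} gives $S(\xbp)\ge S(x)$.
\end{proof}

The following lemma concerns explicit functions of one variable. It is proved in the Appendix.

\begin{lemma}\label{neg}
(a) If $l\ge3$, $r\le\max\{2l,e^{l/\ln l-1}\}$ and $(l,r)\ne(3,5),(3,6)$, then $\Phi^*=0$.

(b) Let $l=3$, and put $\rho_0=3/4$ if $r=5$ and $\rho_0=5/6$ if $r=6$. Then $\Phi\le0$ on $[\rho_0,1]$, and $\sum_k\gamma_kP(\lambda\rho_0^k)<0$ for $0.88\le\lambda\le1$.
\end{lemma}

\section{Stability of Fixed Points for\\ the $(3,5)$ and $(3,6)$ Ensembles}

In this section $l=3$, $r\in\{5,6\}$, and $\rho_0$ is as in Lemma \ref{neg}. From \eqref{Pprime}, $0.67<m_*<0.68$ for $r=5$, and $0.739<m_*<0.74$ for $r=6$. In both cases $\rho_0^2<m_*<\rho_0$, and $P$ is convex on $[0,\rho_0]$.

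With the convention $m_0=1$, define
\begin{align*}
A_k(x)&=m_{k-1}-2m_k+m_{k+1}\\
&=\E[(1-\tanh^2h)^2\tanh^{2k-2}h],\\
w_k(x)&=\gamma_k(1-m_k)+\beta A_k(x),\\
J(x)&=H(x)+\beta(1-m_1),
\end{align*}
where $\beta\in\{0,\frac12\}$ is chosen below. Let $a$ and $b$ be the values of $\tanh^2h$ for independent samples of $x$ and $x'$. Averaging over the signs gives
\[
1-m_1(x\vc x')=\E\,\frac{(1-a)(1-b)}{1-ab},
\]
and the fraction equals $\sum_k(1-a)^2a^{k-1}(1-b^k)$. Together with \eqref{dual} this yields
\begin{equation}\label{J}
J(x\vc x')=\sum_kw_k(x)(1-m_k(x')).
\end{equation}
We also need the bound
\begin{equation}\label{A}
A_k(x)\le\tfrac{10}3\gamma_k(1-m_k)\qquad(k\ge2).
\end{equation}
To see it, put $a=1/(1+v)$. Then
\begin{align*}
\frac{1-a^k}{(1-a)^2a^{k-1}}&\ge\frac kv+\binom{k+1}2+\binom{k+1}3v\\
&\ge\frac{k^2}2+2k\sqrt{\frac{k^2-1}6}\ge1.2k^2\ge\frac{0.3}{\gamma_k}.
\end{align*}

\begin{lemma}\label{stable}
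Let $x$ be a fixed point with $S(x)>0$. Then $m_1\le\rho_0$, and there is $\beta\in\{0,\frac12\}$ such that for all $k\ge1$
\begin{equation}\label{Ek}
E_k:=2(r-1)m_k^{r-2}w_k(x)-w_k(y)<0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Pprime},
\[
E_k=\gamma_kP'(m_k)+\beta\bigl[2(r-1)m_k^{r-2}A_k(x)-A_k(y)\bigr].
\]
Write $m=m_1$. If $m<m_*$, take $\beta=0$. From now on assume $m\ge m_*$ and take $\beta=\frac12$.

Lemmas \ref{cross} and \ref{neg}(b) give $m\le\rho<\rho_0$ and $m_2\le m_*$. Suppose that $m_2>\rho_0m$. Log-convexity of the moments gives $m\rho_0^{k-1}\le m_k\le m_*$ for $k\ge2$. So $S(x)\le\sum_k\gamma_kP(m\rho_0^{k-1})$, which is negative by Lemma \ref{neg}(b). Therefore
\[
m\le\rho_0,\qquad m_2\le\rho_0m .
\]

\emph{The case $k=1$.} The quantity $E_1$ increases with $m_2$ for $m_2\le m$. Substituting $m_2=\rho_0m$ gives
\[
2E_1\le\begin{cases}-2+16m^3-15.3\,m^4,&r=5,\\ -2+20m^4-19.06\,m^5,&r=6.\end{cases}
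\]
These polynomials increase on $[0,\rho_0]$, and at $\rho_0$ they are less than $-0.09$ and $-0.01$ respectively.

For $k\ge2$ put $d_k=m_{k-1}-m_k$. Taylor's formula for $z^{r-1}$ at $m_k$ gives $A_k(y)\ge(r-1)m_k^{r-2}A_k(x)+\binom{r-1}2m_k^{r-3}d_k^2$. Hence
\begin{equation}\label{Ek2}
E_k\le\gamma_kP'(m_k)+\tfrac{r-1}2m_k^{r-3}\bigl[m_kA_k(x)-\tfrac{r-2}2d_k^2\bigr].
\end{equation}
We have $d_2\ge(1-\rho_0)m$, and $d_3\ge d_2^2/(1-m)$ by Cauchy--Schwarz.

\emph{The case $k=2$.} Here $A_2(x)=d_2-d_3\le(1-m)/4$. So the bracket in \eqref{Ek2} is at most
\[
\tfrac14\rho_0m(1-m)-\tfrac{r-2}2(1-\rho_0)^2m^2 .
\]
For $r=5$ this is negative since $m>2/3$, and $P'(m_2)<0$. For $r=6$ it is less than $0.01$ since $m>0.739$. With $m_2\le25/36$ we then get $E_2<-0.0106+0.0084<0$.

\emph{The case $k\ge3$.} Here
\[
m_k\le m_2-d_3\le\rho_0m-\frac{(1-\rho_0)^2m^2}{1-m}.
\]
For $r=5$ this is less than $0.48$. For $r=6$ it is at most $\frac89-\frac{\sqrt{31}}{18}<0.58$. By \eqref{A} and \eqref{Ek2},
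\[
E_k/\gamma_k\le P'(z)+\tfrac53(r-1)z^{r-2}(1-z),\qquad z=m_k .
\]
The right side increases with $z$ on these ranges. It is less than $-0.10$ at $z=0.48$ for $r=5$, and less than $-0.06$ at $z=0.58$ for $r=6$.
\end{proof}

For a fixed point $x$ and a density $\tilde x\succeq x$, put
\begin{align*}
D_x(\tilde x)&=J(y\vc\tilde x)-J(y\vc x)\\
&=\sum_kw_k(y)\bigl(m_k-m_k(\tilde x)\bigr).
\end{align*}
If $m_1<1$, this is at least $1-m_1^{r-1}$ times the distance from $x$ to $\tilde x$.

\begin{lemma}\label{local}
Suppose that $c$ has no atom at $+\infty$, and let $x$ be a fixed point with $S_c(x)>0$. There is $\lambda<1$ such that
\begin{equation}\label{contr}
D_{x'}(T_{c'}\tilde x)\le\lambda D_{x'}(\tilde x)
\end{equation}
whenever $x'=T_{c'}x'$, $\tilde x\succeq x'$, and $(c',x',\tilde x)$ is close enough to $(c,x,x)$. Here $\beta$ is the value that Lemma \ref{stable} gives for $x$.
\end{lemma}

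\begin{proof}
The mass $q=\lim_km_k$ of $x$ at $+\infty$ satisfies $q=1-(1-q^{r-1})^2\le2q^{r-1}$. Since $q\le\rho_0$ and $2\rho_0^{r-2}<1$, we have $q=0$. Fix $K\ge2$ with $m_K<1/4$.

Let $\bar x=c'\vc y'\vc\tilde y$, which is close to $x$. Then $y'\vc T_{c'}\tilde x=\bar x\vc\tilde y$ and $\bar x\vc y'=x'\vc\tilde y$. Writing $m_k'$ and $\tilde m_k$ for the moments of $x'$ and $\tilde x$, we get from \eqref{J}
\begin{align*}
&D_{x'}(T_{c'}\tilde x)=\sum_k\bigl(w_k(\bar x)+w_k(x')\bigr)\bigl(m_k'^{\,r-1}-\tilde m_k^{r-1}\bigr)\\
&\quad\le\sum_k(r-1)m_k'^{\,r-2}\bigl(w_k(\bar x)+w_k(x')\bigr)(m_k'-\tilde m_k).
\end{align*}
We compare the coefficient of $m_k'-\tilde m_k$ with $w_k(y')$. For $k<K$ their ratio is bounded by a constant less than $1$, by \eqref{Ek} and continuity. For $k\ge K$ we have $m_k'<1/4$, and $w_k\le3\gamma_k$ by \eqref{A}. The coefficient is then at most $\frac38\gamma_k\le\frac12w_k(y')$.
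\end{proof}

\begin{lemma}\label{three}
For every BMS channel with $\hh(c)>0$ we have $\hh(c)=S_c(\xbp)$.
\end{lemma}

\begin{proof}
Assume first that $c$ has no atom at $+\infty$, and let $x$ be a maximizing fixed point. For $0\le s\le1$ put
\begin{gather*}
c_s=(1-s)c+s\Delta_0,\\
x_s=\lim_tT_{c_s}^tx,\qquad z_s=\lim_tT_{c_s}^t\Delta_0 .
\end{gather*}
Both families degrade as $s$ grows, and $x_s\preceq z_s$. Also, $x_s$ is the least degraded fixed point of $T_{c_s}$ among those $\succeq x$. By Lemma \ref{ascent}, $S_{c_s}(x_s)\ge S_{c_s}(x)>0$, so Lemmas \ref{stable} and \ref{local} apply to every $x_s$.

The family $z_s$ is right-continuous, because $z_s\preceq z_{s'}\preceq T_{c_{s'}}^t\Delta_0$ for $s'>s$ and all $t$. The family $x_s$ is left-continuous, because its left limit at $s$ is a fixed point of $T_{c_s}$ lying between $x$ and $x_s$.

It is also right-continuous. Indeed $0\le J\le2$, so for $s'>s$ and $\tilde x\succeq x_s$ close to $x_s$, \eqref{contr} gives
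\[
D_{x_s}(T_{c_{s'}}\tilde x)\le\lambda D_{x_s}(\tilde x)+2(s'-s).
\]
If $s'-s$ is small, induction shows that the whole orbit $T_{c_{s'}}^tx_s$ satisfies $D_{x_s}\le2(s'-s)/(1-\lambda)$. This orbit converges to $x_{s'}$.

At $s=1$ we have $x_1=y_1\vc y_1$. So $m=m_1(x_1)$ satisfies $1-m\ge(1-m^{r-1})^2$, whence $m\le2m^{r-1}$. As $m\le\rho_0$, this forces $m=0$, that is, $x_1=\Delta_0=z_1$.

Let $s^*=\inf\{s:x_s=z_s\}$. By right-continuity $x_{s^*}=z_{s^*}$. Suppose that $s^*>0$. For $s$ slightly less than $s^*$ we have $x_s\preceq z_s\preceq x_{s^*}$, so both fixed points are close to $x_{s^*}$. Then \eqref{contr} gives $D_{x_s}(z_s)\le\lambda D_{x_s}(z_s)$, and so $x_s=z_s$. This contradiction shows that $s^*=0$, which means $x=\xbp$.

For a general $c$, apply this to $c'=c\cc\mathrm{BSC}(\epsilon)$. We get $\hh(c)\le\hh(c')=S_{c'}(\xbp(c'))$. Since $\xbp(c)\preceq\xbp(c')\preceq T_{c'}^t\Delta_0$ for all $t$, the right side tends to $S_c(\xbp(c))$ as $\epsilon\to0$.
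\end{proof}

\section{Entropy Estimates on Random Graphs}

In this section we prove \eqref{rs}. All cosets of a linear code are equivalent on a BMS channel. So we may take $\underline X$ uniform in $\{0,1\}^n$ and reveal its syndrome along with $\underline Y$.

We work in the configuration model. Give each variable $l$ sockets, and order the $nl$ sockets uniformly at random. The first $rj$ sockets form $j$ \emph{checks}, each of which reveals the parity of its $r$ bits. The next $s$ are \emph{leaves}, whose bits are observed through independent copies of a fixed channel $y$. The next $\nu$ are \emph{pins}, whose bits are revealed, where $\nu$ is uniform in $\{0,\dots,L-1\}$. The other sockets are \emph{free}. We always keep $nl-rj-s\ge rL$, and let $n\to\infty$ before $L\to\infty$.

Let $\mathcal O$ consist of the positions and outcomes of all these observations, together with $\underline Y$. Put $\mathcal H_n(j,s)=H(\underline X|\mathcal O)$. A single check, leaf or pin changes the entropy by at most $\ln2$. Hence exchanging two sockets in the ordering changes it by at most $2\ln2$.

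The next statement is a version of the pinning lemma \cite{Mon08,CKPZ}.

\begin{lemma}\label{pin}
Fix $K$ and a continuous function $\varphi$ of laws on $\{0,1\}^K$. Let $\mu$ be the posterior law, given $\mathcal O$, of the bits at $K$ distinct random free sockets. Let $\mu_1,\dots,\mu_K$ be the posterior marginals at $K$ independent random free sockets. Then
\[
\E\varphi(\mu)=\E\varphi(\mu_1\otimes\dots\otimes\mu_K)+o_L(1),
\]
uniformly in $n$, $j$ and $s$.
\end{lemma}

\begin{proof}
Let $a_\nu$ be the expected conditional entropy of the bit at a random free socket when there are $\nu$ pins. The sequence $a_\nu$ is nonincreasing and lies in $[0,\ln2]$. By the chain rule, the expected relative entropy of $\mu$ with respect to the product of its marginals is
\[
\frac1L\sum_{\nu<L}\sum_{i<K}(a_\nu-a_{\nu+i})\le\frac{K^2\ln2}{2L}.
\]
Apply Pinsker's inequality and the uniform continuity of $\varphi$. Sampling with replacement changes the law of the sockets by at most $K^2/L$ in total variation.
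\end{proof}

Let $x_{\mathcal O}$ be the symmetric density for which $|\tanh h|$ has the law of the absolute posterior bias at a random free socket. Put $y_{\mathcal O}=x_{\mathcal O}^{\cc(r-1)}$ and $q_k=m_k(x_{\mathcal O})$. Consider three operations on random free sockets. Each changes the entropy by a continuous function of $\mu$. By Lemma \ref{pin} and \eqref{dual}, the expected changes are, up to $o_L(1)$, as follows.
\begin{enumerate}
\item[(i)] Adding a check gives $-\E H(x_{\mathcal O}^{\cc r})$.
\item[(ii)] Adding $r$ leaves gives $-r\,\E\sum_k\gamma_k(1-q_k)m_k(y)$.
\item[(iii)] Adding a new variable, with its channel output and $l$ checks that each use $r-1$ free sockets, gives $\E[H(c\vc y_{\mathcal O}^{\vc l})-lH(y_{\mathcal O})]$.
\end{enumerate}
For (iii), the new bit contributes $H(c)$, and we subtract the conditional entropy of the $l$ new parities. For independent bits the latter is $lH(y_{\mathcal O})+H(c)-H(c\vc y_{\mathcal O}^{\vc l})$. The same computation applies when a fixed number of operations is performed at once.

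\begin{proof}[Proof of \eqref{rs}]
Put $N=nl/r-L$. Then $\mathcal H_n(N,0)$ differs by $O(L)$ from the mean conditional entropy of the code.

\emph{Lower bound.} Fix $x$, and use leaves with channel $y=x^{\cc(r-1)}$. Apply (i) and (ii) to the system with $j$ checks and $s=r(N-j-1)$ leaves. Up to $o_L(1)$,
\begin{align*}
&\mathcal H_n(j+1,s)-\mathcal H_n(j,s+r)\\
&\qquad=\E\sum_k\gamma_k\bigl[q_k^r-1+r(1-q_k)m_k^{r-1}\bigr]\\
&\qquad\ge(r-1)H(x^{\cc r})-rH(y).
\end{align*}
We used $q^r\ge rqm^{r-1}-(r-1)m^r$. This holds for either parity of $r$, because $q_k\ge0$. Now sum over $0\le j<N$, and use $\mathcal H_n(0,rN)=nH(c\vc y^{\vc l})+O(L)$. We obtain $\liminf_n\mathcal H_n(N,0)/n\ge S_c(x)-o_L(1)$.

\emph{Upper bound.} Start from the system with $n$ variables, $N-l(r-1)$ checks and no leaves. Performing (i) $l(r-1)$ times produces the system of $\mathcal H_n(N,0)$. Performing instead (iii) $r$ times produces the system of $\mathcal H_{n+r}(N+l,0)$, conditioned on the $rl$ new sockets lying in distinct checks.

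This event has probability $1-O(L/n)$. Two conditionings on the positions of these sockets can be coupled so as to differ by at most $rl$ exchanges. Hence the conditioning changes the mean entropy by $O(L/n)$, and
\begin{align*}
&\mathcal H_{n+r}(N+l,0)-\mathcal H_n(N,0)\\
&\qquad=r\,\E S_c(x_{\mathcal O})+o_L(1)+O(L/n).
\end{align*}
Bound $S_c(x_{\mathcal O})$ by $\hh(c)$ and sum over $n$ in steps of $r$. With the lower bound, this gives $\frac1n\E\ln Z\to\hh(c)$ in the configuration model.

\emph{Concentration.} By the exchange bound and Azuma's inequality, $\E_{\underline h}\ln Z$ has variance $O(n)$. Now fix the graph, and let $Z_i$ be the part of $Z$ with $s_i=0$, which does not depend on $h_i$. The ratio $Z_i/Z$ is the posterior probability of the true value of bit $i$, so
\[
\E_{\underline h}\ln^2(Z_i/Z)\le2\max_{0\le q\le1}q\ln^2q<2 .
\]
The Efron--Stein inequality gives $\mathrm{Var}_{\underline h}\ln Z\le2n$. Thus \eqref{rs} holds in the configuration model. The graph is simple with probability bounded away from $0$, and is then uniform in $\mathcal B(l,r,n)$. So \eqref{rs} holds there too.
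\end{proof}

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}

Put $c_\epsilon=(1-\epsilon)c+\epsilon\Delta_\infty$. For fixed $t$, $x$ and $\epsilon\ge0$, the messages described in Theorem \ref{t1} satisfy
\begin{equation}\label{lln}
\lim_{n\to\infty}\E\bigl|\fB(\underline\eta)-S_c(T_{c_\epsilon}^tx)\bigr|=0 .
\end{equation}
Indeed, $\fB$ is an average of functions of neighborhoods of bounded radius, and all but $o(n)$ of these are trees with high probability. Each function is a signed sum of boundedly many terms $\ln(1+e^{-2\eta})$. The negative part of each such $\eta$ is at most a bounded sum of negative parts of fields and initial messages. These have exponential tails, since $\E e^{-2h}\le1$ for a symmetric density. So second moments are bounded, and \eqref{lln} is a law of large numbers.

\begin{proof}[Proof of Theorem \ref{t1}]
It remains to prove \eqref{approx}. Let $x^*$ be a maximizing fixed point, and put $x_\epsilon=\lim_tT_{c_\epsilon}^tx^*$. This density improves as $\epsilon$ grows. By Lemma \ref{ascent},
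\[
\hh(c)\ge S_c(x_\epsilon)\ge S_{c_\epsilon}(x_\epsilon)\ge S_{c_\epsilon}(x^*)\ge\hh(c)-\epsilon\ln2 .
\]
Choose $\epsilon\in(0,\delta/4)$ at which the monotone function $m_1(x_\epsilon)$ has a finite derivative, and take $x=x_\epsilon$. By \eqref{rs} and \eqref{lln}, the first term of \eqref{approx} contributes at most $\epsilon\ln2$.

For the second term, work on the computation tree. Let $U_t$ be the $\tanh$ of the message at the root after $t$ iterations. Let $U_t^j$ be its value when the bit at vertex $j$ is revealed. Both are posterior means, so
\[
I_t:=\sum_{j}\E(U_t^j-U_t)^2=\sum_j\bigl(\E(U_t^j)^2-\E U_t^2\bigr),
\]
where $j$ runs over the vertices at depth $t$. The messages leaving any given depth are i.i.d. with density $x_\epsilon$. Differentiating in the probability of revealing each bit therefore gives
\[
\frac{d}{d\epsilon'}m_1\bigl(T_{c_{\epsilon'}}^tx_\epsilon\bigr)\Big|_{\epsilon'=\epsilon}=\frac1{1-\epsilon}\sum_{s<t}I_s .
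\]
For $\epsilon'>\epsilon$ we have $T_{c_{\epsilon'}}^tx_\epsilon\succeq x_{\epsilon'}$. So the left side is at most the derivative of $m_1(x_\epsilon)$, for every $t$. Hence $I_t\to0$.

Given the fields at depths less than $t$, the variables $U_t$ and $U_{t+1}$ are the same function of two independent i.i.d. families of messages at depth $t$. The Efron--Stein inequality gives $\E(U_{t+1}-U_t)^2\le2I_t$. Thus $\limsup_n\E\,\mathrm{err}(\underline\eta)\le2\epsilon+\sqrt{2I_t}$, and it suffices to take $t$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
If $\hh(c)=0$, then $S_c(\xbp)\le0$. If $\hh(c)>0$, then $\hh(c)=S_c(\xbp)$. For $(3,5)$ and $(3,6)$ this is Lemma \ref{three}. For the other degrees in the stated range $\Phi^*=0$, by Lemma \ref{neg}(a) when $l\ge3$, and Corollary \ref{cor} applies. The last claim follows from Corollary \ref{cor} and $\hh(c)\ge S_c(\Delta_0)=H(c)-\frac lr\ln2$. In all cases \eqref{bp} follows from \eqref{rs} and from \eqref{lln} with $x=\Delta_0$ and $\epsilon=0$.
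\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
The idea is that a few flips make the entropy positive, while the erasures trap BP at a fixed point of negative Bethe entropy. The channel $c$ is degraded with respect to both $\mathrm{BSC}(p)$ and $\mathrm{BEC}(\epsilon)$. Bounding the entropy of the noise syndrome bit by bit, as Gallager did, gives
\begin{equation}\label{gal}
\hh(c)\ge h_2(p)-\frac lr\,h_2(rp)\qquad(rp\le\tfrac12).
\end{equation}

Let $\xi>0$ solve $e^\xi=1+(l-1)\xi$. This is the unique minimizer of $\zeta/(1-e^{-\zeta})^{l-1}$ over $\zeta>0$. Call the minimum $\kappa$. Choose
\[
p=r^{-1-1/l},\qquad\epsilon=\frac{\xi/r}{(1-(1-\xi/r)^{r-1})^{l-1}} .
\]
As $r\to\infty$ we have $r\epsilon\to\kappa$ and $rh_2(p)\to0$. By \eqref{gal}, $\hh(c)\ge p(l^{-1}\ln r-l)>0$ for large $r$.

Let $m_k=m_k(\xbp)$. Since $\mathrm{BEC}(\xi/r)$ is a fixed point for the channel $\mathrm{BEC}(\epsilon)$, we have $r(1-m_k)\ge\xi$. Next we claim that, for fixed $k$ and $t\ge1$,
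\[
r\bigl(1-m_k(T^t\Delta_0)\bigr)\to\zeta_t,
\]
where $\zeta_1=\kappa$ and $\zeta_{t+1}=\kappa(1-e^{-\zeta_t})^{l-1}$. Indeed, the BSC part of $c$ contributes at most $4kpr\to0$. If the claim holds at step $t$, every moment of the check output tends to $e^{-\zeta_t}$, so that output converges to $\mathrm{BEC}(1-e^{-\zeta_t})$. The erasure part of $c$ then contributes $\zeta_{t+1}$.

Now $\zeta_t\downarrow\xi$ and $\xbp\preceq T^t\Delta_0$. Hence $r(1-m_k)\to\xi$ for each $k$, and $rP(m_k)\to Q(\xi)$, where
\[
Q(\zeta)=\zeta+(l-1)\zeta e^{-\zeta}-l(1-e^{-\zeta}).
\]
We have $Q(0)=0$, and $Q'(\zeta)=1-(1+(l-1)\zeta)e^{-\zeta}<0$ on $(0,\xi)$. So $Q(\xi)<0$. Finally $P(z)\le1-z$ and $\xbp\preceq c$, whence
\[
r\sum_{k>K}\gamma_kP(m_k)\le r\epsilon\sum_{k>K}\gamma_k+rh_2(p).
\]
By \eqref{SP}, $\limsup_r rS(\xbp)\le Q(\xi)\ln2<0$.

For large $l$ and $r\ge e^{5l}$, choose instead $\epsilon=l/(4r)$, and $p<1/2$ with $h_2(p)=\epsilon\ln2$. Then $p\le1/r$, so $p\ln r\le h_2(p)$ and $rp\le(\ln2)/20$. Thus $h_2(rp)<\frac14\ln2$, and \eqref{gal} is positive.

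Since $(1-\epsilon/2)^{r-1}\le e^{-l/9}$, density evolution for $\mathrm{BEC}(\epsilon)$ degrades $\mathrm{BEC}(\epsilon/2)$ when $l$ is large. Hence $m_k\le1-\epsilon/2$. The function $P(z)-(1-z)+l/r$ is increasing, and is at most $l^2e^{-l/9}/r$ at $z=1-\epsilon/2$. With $H(\xbp)\le H(c)\le2\epsilon\ln2$, \eqref{SP} gives
\[
S(\xbp)\le\frac{\ln2}r\Bigl(-\frac l2+l^2e^{-l/9}\Bigr)<0 .\qedhere
\]
\end{proof}

\section{Appendix}

We prove Lemma \ref{neg}. For $v>0$ define
\begin{gather*}
\psi(v)=\sum_k\gamma_k(1-e^{-kv})=h_2\Bigl(\frac{1-e^{-v/2}}2\Bigr),\\
\sigma(v)=-v\psi''(v),\qquad\omega(v)=\frac{\psi(v)}v-\psi'(v)=\frac1v\int_0^v\sigma .
\end{gather*}
The function $\phi(\tau)=\Phi(e^{-\tau})$ equals $\psi(\tau)-\frac M{r-1}\psi((r-1)\tau)+\frac{M-1}r\psi(r\tau)$. Therefore
\begin{equation}\label{int}
\frac{\phi(\tau)}\tau=\int_1^{r-1}\omega(j\tau)\frac{dj}j-(M-1)\int_{r-1}^r\omega(j\tau)\frac{dj}j ,
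\end{equation}
and $\phi'(\tau)$ is given by the same expression with $\sigma$ in place of $\omega$.

\emph{Shape of $\sigma$ and $\omega$.} Put $b=1/(e^v-1)$ and $f=\sum_ke^{-kv}/(2k-1)$. Then $\psi'=f/2$, $f'=-(b+f)/2$ and $\sigma=v(b+f)/4$. Differentiating twice,
\[
4\sigma''=-(b+f)\bigl(1-\tfrac v4\bigr)+b(1+b)\bigl[v(\tfrac32+2b)-2\bigr].
\]
Use $vb\le1-\frac v2+\frac{v^2}{12}$ and $f\ge b(1-e^{-v})$. For $v\le1.1$ this gives
\[
\frac{4\sigma''}b\le\Bigl(1+\frac v2+\frac{v^2}{12}\Bigr)\Bigl(\frac12+\frac v6\Bigr)-(2-e^{-v})\Bigl(1-\frac v4\Bigr).
\]
The right side is convex on $[0,1.1]$ and negative at both ends. So $\sigma$ is concave on this interval. It decreases on $[1,\infty)$, since each term of $\sigma=\sum_k kve^{-kv}/(4k-2)$ does.

It follows that $\sigma$ and its running mean $\omega$ are unimodal, that $\omega$ is concave on $[0,1.1]$, and that $v\omega(v)$ is increasing. Direct evaluation gives, to four decimals,
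\[
\begin{array}{c|ccccc}
v&0.5&0.6&1.5&2.34&2.5\\\hline
\omega&0.2897&0.2899&0.2635&0.2255&0.2184\\
\sigma&0.2942&0.2883&&&
\end{array}
\]
Since $v\omega'=\sigma-\omega$, the maximum of $\omega$ is attained in $(0.5,0.6)$. The tangent at $0.6$ then shows that $\omega<0.291$ everywhere.

\emph{A criterion.} Let $1\le j'\le r-1\le j\le r$ and $r\tau\le v_0$. Unimodality gives
\[
\omega(j\tau)\ge\min\{\omega(j'\tau),\omega(v_0)\}\ge\omega(j'\tau)\,\omega(v_0)/0.291 .
\]
By \eqref{int}, $\Phi\le0$ on $[e^{-v_0/r},1]$ provided that
\begin{equation}\label{crit}
(M-1)\,\omega(v_0)\ln\frac r{r-1}\ge0.291\ln(r-1).
\end{equation}

\emph{Part (a).} Put $\tau_*=-\ln m_*$. We need \eqref{crit} for some $v_0\ge r\tau_*$. The mean of $e^{j\tau_*}$ over $j=0,\dots,r-2$ is $l-1$. By convexity this mean is at least $(e^v-1)/v$ with $v=(r-2)\tau_*$. So we may take $v_0=r\xi/(r-2)$ for any $\xi>0$ with $e^\xi\ge1+(l-1)\xi$.

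For $(3,4)$ we have $m_*=(1+\sqrt{21})/10$, so $v_0=2.34$ is admissible. Then \eqref{crit} holds, the two sides being $0.324$ and $0.320$.

For $l=4$ take $\xi=1.91$. Then $v_0>2.5$, so $\omega(v_0)\ge0.545/v_0$. For $r=5,6,7,8$ the left side of \eqref{crit} exceeds $0.420$, $0.485$, $0.534$, $0.571$. The right side is below $0.404$, $0.469$, $0.522$, $0.567$.

For $l\ge5$ take $\xi=1.69\ln(l-1)$. Then $v_0>2.34$, so $\omega(v_0)\ge0.527/v_0$. Also $M-1\ge(l-1)(r-\frac54)$ and $\ln\frac r{r-1}\ge1/(r-\frac12)$. Thus \eqref{crit} follows from
\begin{equation}\label{big}
1.07\,\frac{l-1}{\ln(l-1)}\ge\frac{r(r-\frac12)\ln(r-1)}{(r-2)(r-\frac54)} .
\end{equation}
The right side is less than $3$ for $6\le r\le10$. Its excess over $\ln(r-1)$ decreases in $r$, and is less than $\frac34$ at $r=11$. So it never exceeds $\max\{3,\ln r+\frac34\}$. The left side is at least $l/\ln l-\frac14$. It is also at least $\ln(2l)+\frac34>3$, as one sees by checking $l=5$ and comparing derivatives. This proves \eqref{big} in the stated range.

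\emph{Part (b).} Put $C(z)=\sum_k\gamma_kz^k=\ln2-h_2(\frac{1-\sqrt z}2)$. The function $G(\lambda)=\sum_k\gamma_kP(\lambda\rho_0^k)$ is convex on $[0,1]$, because $P$ is convex on $[0,\rho_0]$. Explicitly,
\begin{align*}
G(\lambda)={}&(1-\tfrac3r)\ln2-\lambda C(\rho_0)+2\lambda^{r-1}C(\rho_0^{r-1})\\
&-(2-\tfrac3r)\lambda^rC(\rho_0^r).
\end{align*}
The values are
\[
\begin{array}{c|cc}
&r=5&r=6\\\hline
C(\rho_0)&0.44737&0.51404\\
C(\rho_0^{r-1})&0.16783&0.21719\\
C(\rho_0^r)&0.12386&0.17833\\
G(0.88)&-0.0066&-0.0008\\
G(1)&-0.0079&-0.0006
\end{array}
\]
So $G<0$ on $[0.88,1]$.

For $r=5$, \eqref{crit} holds with $v_0=1.5>5\ln\frac43$, the two sides being $0.412$ and $0.403$. Hence $\Phi\le0$ on $[\frac34,1]$.

For $r=6$ let $\tau\le\ln\frac65$, so that $\sigma$ is concave on $[0,6\tau]$. If $\sigma(5\tau)<\sigma(6\tau)$, then $\sigma\le\sigma(5\tau)$ on $[\tau,5\tau]$ and $\sigma\ge\sigma(5\tau)$ on $[5\tau,6\tau]$. In that case
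\[
\phi'(\tau)\le\sigma(5\tau)\bigl(\ln5-9\ln\tfrac65\bigr)<0 .
\]
Otherwise, concavity gives $\sigma(\tau)\le5\sigma(5\tau)-4\sigma(6\tau)$, and so
\[
\tau\phi''(\tau)=10\sigma(5\tau)-9\sigma(6\tau)-\sigma(\tau)\ge0 .
\]
By concavity again, the first case occurs on an initial interval of values of $\tau$. Thus $\phi$ first decreases from $\phi(0)=0$ and is convex afterwards. Since $\phi(\ln\frac65)=G(1)<0$, we conclude that $\Phi\le0$ on $[\frac56,1]$.\hfill$\square$

\end{document}
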